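\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbH}{\mathbb{H}}
\newcommand{\dbP}{\mathbb{P}}
\newcommand{\dbQ}{\mathbb{Q}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\grk}{\mathfrak{k}}
\newcommand{\grm}{\mathfrak{m}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}

\title[Small Galois groups and function fields]{Recognizing function fields from small Galois groups}
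\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a function field in at least two variables over an arbitrary field of characteristic $0$, and let $K$ be any field. Suppose that both contain a root of unity of prime order $p$. We prove that every isomorphism between the small Galois groups $(G_K)_{[3]}$ and $(G_L)_{[3]}$ comes from a unique place from $K$ to $L$. It follows that such function fields are classified by $G_{[3]}$, and also by their Witt rings. When $L$ has finite transcendence degree over $\dbQ$, we determine all fields with the same small Galois group as $L$.
\end{abstract}

\maketitle

\section{Introduction}
Some fields can be recognized among all fields from their Galois groups. By the Artin--Schreier theorem, a field is real closed exactly when its absolute Galois group has order $2$. Efrat \cite{Efrat95} and Koenigsmann \cite{Koenigsmann95}, completing work of Neukirch and Pop, proved that a field with the absolute Galois group of $\dbQ_p$ is $p$-adically closed. In both theorems an ordering or a valuation has to be created out of the group. Far smaller groups suffice for this task. Orderings are visible in the $W$-group \cite{MinacSpira90}, and Efrat and Min\'a\v c \cite{EM12} detected valuations in its pro-$p$ analog $G_{[3]}$; see also \cite{Topaz17}.

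Here we show that for function fields of characteristic $0$ this small group encodes the field itself. Fix a prime $p$. For a field $F$ containing a root of unity $\zeta$ of order $p$, with absolute Galois group $G=G_F$, put $G^{(2)}=G^p[G,G]$ and
\[
G^{[2]}=G/G^{(2)},\qquad G_{[3]}=G/G^{q}[G^{(2)},G],
\]
where $q=p$ for $p>2$ and $q=4$ for $p=2$.

There is an obvious way to change a field without changing $G_{[3]}$. A field $K$ has the same maximal pro-$p$ Galois group as its residue field $\bar K_v$, assumed to be of characteristic $0$, if the valuation $v$ satisfies
\begin{enumerate}
\item[(i)] $v(K^\times)=pv(K^\times)$;
\item[(ii)] $1+\grm_v\leq (K^\times)^p$.
\end{enumerate}

Now let $L$ be a finitely generated extension, of transcendence degree at least $2$, of any field of characteristic $0$. Let $K$ be an arbitrary field, and assume that both fields contain $\zeta$. Our main result (Theorem \ref{main}) attaches to every isomorphism $(G_L)_{[3]}\cong(G_K)_{[3]}$ a unique valuation $v$ on $K$ satisfying (i) and (ii), and a unique embedding $\bar K_v\to L$, which induce the given map on $G^{[2]}$ up to a scalar. If $K$ is also a function field in at least two variables, then $v$ is trivial and $K\cong L$ (Corollary \ref{isom}). No relation between the two ground fields is assumed. If $L$ has finite transcendence degree over $\dbQ$, then $\bar K_v\cong L$ for every $K$ (Corollary \ref{characterization}). For example, the fields with the same Witt ring as $\dbQ(x,y)$ are precisely those having a valuation with residue field $\dbQ(x,y)$ which satisfies (i) and (ii) for $p=2$.

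The proof has two main ingredients. The first is a local theory for valuations $w$ of residue characteristic $p$. The usual theory of rigid elements sees value groups modulo $p$. At these wild valuations we recover much more, namely a ring homomorphism from a valuation ring of $K$ to $O_w/p$ (\S\S\ref{five}--\ref{wild}). The second is potential theory on Berkovich curves. As $w$ moves along such a curve, each element of $K$ defines a harmonic function, and a genus estimate shows that this function has finitely many zeros and poles (\S\ref{harmonic}). This gives a product formula on the unknown field $K$, from which we construct the embedding (\S\S\ref{pencils}--\ref{valuations}).

The reconstruction of function fields from nilpotent Galois groups was proposed by Bogomolov \cite{Bogomolov91}. For pro-$p$ groups and constants $\bar\dbF_\ell$ it was carried out by Bogomolov--Tschinkel \cite{BT08} and Pop \cite{Pop12}. Topaz \cite{Topaz16} proved a mod-$p$ version which uses additional data. The recent preprint \cite{OpenAI1} proves the mod-$p$ statement, in every characteristic other than $p$, when both $K$ and $L$ are function fields over algebraically closed fields. Over other constant fields there are reconstruction theorems from integral or rational Milnor $K$-theory \cite{CP21}, \cite{Topaz22}. Witt equivalence of function fields over global fields was studied by G{\l}adki and Marshall \cite{GM17}. Valuations of residue characteristic $p$ were recovered from finitely generated pro-$p$ Galois groups in \cite{KS} and \cite{Pstragowski}.

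Several ideas are borrowed. Describing wild symbols by logarithmic differentials goes back to Kato and Bloch--Kato \cite{BK86}. Derivations are used in \cite{OpenAI2} to reconstruct function fields of characteristic $p$ from Milnor $K$-theory modulo $p$, and \S\ref{five} is in a similar spirit. The passage from a bounded family of curves to a pencil (Lemma \ref{family}) is a variant of the incidence method of \cite{OpenAI1}. No result of these two preprints is used in our proofs.

\section{Galois-theoretic preliminaries}
Let $F$ be a field containing $\zeta$. Put $V(F)=F^\times/(F^\times)^p$, and let $(a)_F\in H^1(G_F,\dbZ/p)$ be the Kummer class of $a\in F^\times$. The following are equivalent \cite[Ch.\ 4 and 8]{GS}: $(a)_F\cup(b)_F=0$; the symbol $\{a,b\}$ vanishes in $K_2^M(F)/p$; the element $b$ is a norm from $F[\alpha]$, where $\alpha^p=a$. In characteristic $0$ this norm has the form
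\begin{equation}\label{norm}
N\Bigl(\sum_{i=0}^{p-1}c_i\alpha^i\Bigr)=\sum_{i=0}^{p-1}c_i^pa^i+pQ,
\end{equation}
where $Q$ is a form of degree $p$ in the $c_i\alpha^i$ with integer coefficients. Hence, for any valuation, the value of $Q$ is at least the minimal value of the $c_i^pa^i$.

\begin{defin}
An isomorphism $\theta\colon V(K)\to V(L)$ is \textbf{compatible} if, for all $x,y\in K^\times$, one has $(x)_K\cup(y)_K=0$ if and only if $(\theta x)_L\cup(\theta y)_L=0$.
\end{defin}

A cup product of two classes of degree $1$ vanishes on $G_F$ if and only if it vanishes on $(G_F)_{[3]}$ \cite{EM17}. Therefore every isomorphism $(G_L)_{[3]}\to(G_K)_{[3]}$ induces a compatible isomorphism. When $p=2$, Harrison's criterion \cite{PSCL94} says that a compatible isomorphism taking $-1$ to $-1$ exists if and only if the Witt rings of $K$ and $L$ are isomorphic.

From now on $K$ and $L$ contain $\zeta$, the map $\theta$ is compatible, and $L$ is finitely generated of transcendence degree at least $2$ over a field $l$ of characteristic $0$. We also write $\theta(x)$ for a representative in $L^\times$. Enlarging $l$ inside $L$, we may assume that the transcendence degree is $2$ and that $l$ is algebraically closed in $L$.

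Fix a smooth projective model $X$ of $L/l$, and put $\bar L=L\bar l$. A \textbf{divisor} of $L$ is a prime divisor on some smooth projective model, viewed as a valuation. A \textbf{pencil} is a subfield $F$ of transcendence degree $1$ over $l$ which is algebraically closed in $L$. A divisor is \textbf{horizontal} for $F$ if it is trivial on $F$, and \textbf{vertical} otherwise. The same terms apply to $\bar L/\bar l$.

We note that $\theta(-1)=-1$. This needs proof only for $p=2$. The relations $(x)_K\cup(-x)_K=0$ then give $(a)_L\cup(-\theta(-1))_L=0$ for all $a$. But by Hilbert's irreducibility theorem, every quadratic extension of $L$ has an inert divisor, so its norm is not surjective.

\section{The five-term relation}\label{five}
The result of this section will be applied twice, first in characteristic $p$ and then in characteristic $0$. Here $K$ may be any field.

Let $R$ be a commutative local ring, let $\Omega$ be a vector space over an extension of its residue field, and let $\omega\colon K^\times\to\Omega$ be a homomorphism. Call $x$ \textbf{regular} if $\omega(x)\neq0$, and call $x,y$ \textbf{independent} if $\omega(x),\omega(y)$ are linearly independent. Suppose that an element $r(x)\in R$ is given for each regular $x$. Call a regular $x$ \textbf{admissible} if $r(x)$ and $1-r(x)$ are units. We assume:
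\begin{enumerate}
\item[(A)] For independent $x,y$ there are a subgroup $S\leq K^\times$ containing $-1,x,y$, and a homomorphism $\delta=(\delta_1,\delta_2)\colon S\to R^2$ taking these three elements to $0$, $(1,0)$, $(0,1)$, such that $\omega(z)=\delta_1(z)\omega(x)+\delta_2(z)\omega(y)$ on $S$. Moreover, for regular $z\in S$ one has $1-z\in S$ and $\delta(1-z)=r(z)\delta(z)$.
\item[(B)] The vectors $\omega(g)$, with $g$ admissible, take infinitely many values modulo every subspace of dimension at most $1$.
\end{enumerate}
A homomorphism $\delta$ from $K^\times$ to an $R$-module is \textbf{logarithmic} if $\delta(-1)=0$ and $\delta(1-x)=r(x)\delta(x)$ for all regular $x$.

\begin{prop}\label{place}
There are a valuation ring $O$ of $K$ and a local homomorphism $\pi\colon O\to R$ with the following properties.
\begin{enumerate}
\item[(a)] A regular $x$ lies in $O$ if and only if $1-r(x)$ is a unit, and then $\pi(x)=r(x)/(r(x)-1)$.
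\item[(b)] For every logarithmic $\delta$, the map $d(x)=\pi(x)\delta(x)$, $d(0)=0$, is additive on $O$.
\end{enumerate}
\end{prop}
\begin{proof}
For regular $x$ put $P(x)=[r(x):r(x)-1]\in\dbP^1(R)$, and regard $R$ as a subset of $\dbP^1(R)$. By (A), $r(1/x)=1-r(x)$, so $P(1/x)=1/P(x)$. For admissible $x$ we get $r(1-x)=1/r(x)$, so $1-x$ is admissible and $P(1-x)=1-P(x)$.

Let $x,y$ be independent, with $P(x),P(y)\in R$. Write $r,r',r''$ for $r(x),r(y),r(xy)$, and put $z=-y(1-x)/(1-y)$. Then $1-z=(1-xy)/(1-y)$, and
\[
\delta(z)=(r,1-r'),\qquad \delta(1-z)=(r'',r''-r').
\]
Thus $z$ is regular, and the second vector is $r(z)$ times the first. It follows that $r''(1-r)(1-r')=rr'(r''-1)$ and $r(z)=(r''-r')/(1-r')$. This means that
\begin{equation}\label{fiveterm}
P(xy)=P(x)P(y),\qquad P(z)=-P(y)\frac{1-P(x)}{1-P(y)}.
\end{equation}
Passing to inverses, we see that $P(xg)=P(x)P(g)$ whenever $g$ is admissible and $x,g$ are independent.

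\medskip

\textbf{Step 1:} \textsl{The vectors $\omega(g)$, $g$ admissible, do not lie on finitely many affine lines.}
Otherwise one of these lines, say $A$, contains infinitely many of them. Let $g$ be admissible with $\omega(g)$ not parallel to $A$. A product of two independent admissible elements is admissible. So $A+\omega(g)$ also contains infinitely many of the vectors, and is one of the lines. This contradicts (B).

We may therefore always choose admissible elements subject to finitely many regularity and independence conditions.

\medskip

\textbf{Step 2:} \textsl{Multiplication.}
For $z\in K^\times$ put $\pi(z)=P(g)^{-1}P(zg)$, where $g$ is admissible and $zg$ is regular. This does not depend on $g$, since for a sufficiently general admissible $g'$ one has $P(zg)P(g')=P(zgg')=P(zg')P(g)$. Likewise $\pi=P$ on regular elements, $\pi(1/z)=1/\pi(z)$, and $\pi$ is multiplicative on
\[
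O=\{z\in K^\times\mid\pi(z)\in R\}\cup\{0\},
\]
where $\pi(0)=0$. For each $z\in K^\times$, either $z$ or $1/z$ is in $O$, and both are if and only if $\pi(z)$ is a unit.

\medskip

\textbf{Step 3:} \textsl{Addition.}
Let $x\in O$ be regular. The second formula in (\ref{fiveterm}), with $y$ admissible, gives $\pi(1-x)=-\pi(-1)(1-\pi(x))$. Taking $x$ admissible shows that $\pi(-1)=-1$. Also $(1-\pi(x))r(x)=-\pi(x)$. Consequently,
\begin{equation}\label{additive}
a-b\in O,\qquad \pi(a-b)=\pi(a)-\pi(b),\qquad d(a-b)=d(a)-d(b)
\end{equation}
for nonzero $a,b\in O$ such that $a/b$ is regular.

Now let $z\in O\setminus\{0,1\}$ be non-regular, and put $z'=1-z$. Choose an admissible $g$, independent of $z'$ if $z'$ is regular. Then (\ref{additive}) applies to $g,z$. Moreover $\omega(g-z)=(1-r(z/g))\omega(g)$ is a nonzero multiple of $\omega(g)$, so $(g-z)/z'$ is regular. If $z'\notin O$, then in
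\[
(g-1)/z'=(g-z)/z'-1
\]
the map $\pi$ takes the left side to a non-unit and the right side to a unit. Hence $z'\in O$, and (\ref{additive}) applies to $g-z,z'$, whose difference is $g-1$. We obtain $\pi(z)+\pi(z')=1$ and $d(z)+d(z')=0$. By multiplicativity, (\ref{additive}) now holds for all $a,b\in O$.
\end{proof}

\section{Wild valuations}\label{wild}
In this section $w$ is a real valuation on $L$ with $w(p)=1$, whose residue field $\kappa$ has transcendence degree $2$ over the residue field of $l$. Then $\kappa$ is a function field in two variables, so $[\kappa:\kappa^p]\geq p^2$. Put $R=O_w/p$. Values of elements of $R$ are understood to be truncated at $1$.

Let $\grk$ be the fraction field of the graded ring of $(L,w)$. Taking leading forms embeds $L^\times/(1+\grm_w)$ in $\grk^\times$. A comparison of homogeneous components shows that this embedding is injective modulo $p$th powers, and that $p$-independent elements of $\kappa$ remain so in $\grk$. For $a\in L^\times$ let $\dlog a\in\Omega^1_\grk$ be the logarithmic differential of its leading form. Put $\omega(x)=\dlog\theta(x)$.

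If $\dlog a,\dlog b$ are linearly independent, then the leading forms of $a,b$ are $p$-independent. Hence
\begin{equation}\label{orthogonal}
w\Bigl(\sum_{0\leq i,j<p}c_{ij}^pa^ib^j\Bigr)=\min_{i,j}w(c_{ij}^pa^ib^j).
\end{equation}
The analogous formula for $a$ alone holds if $\dlog a\neq0$. For regular $x$ put $a=\theta(x)$, write $\theta(1-x)$ as a norm (\ref{norm}), and define
\begin{equation}\label{r}
r(x)=\frac{\sum_i i\,c_i^pa^i}{\sum_i c_i^pa^i}\in R .
\end{equation}

\begin{lem}
The element $r(x)$ is well defined, and {\rm(A)} and {\rm(B)} hold.
\end{lem}
\begin{proof}
(A): Let $a=\theta(x)$ and $b=\theta(y)$. Call a finite sum $\sum_kc_k^pa^{i_k}b^{j_k}$ \emph{reduced} if its value is the least value of its terms. Let $S'$ consist of all $f\in L^\times$ which equal a reduced sum up to a factor in $1+pO_w$. It is closed under multiplication and contains $-1$ and all $p$th powers, so it is a group. Put
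\[
\delta(f)=\sum_k(i_k,j_k)\,c_k^pa^{i_k}b^{j_k}/f\in R^2 .
\]
Modulo $pfO_w$, the terms with given exponents modulo $p$ add up to a single term $c_{ij}^pa^ib^j$. By (\ref{orthogonal}), applied to the difference of two representations, this term is determined by $f$ modulo $pfO_w$. So $\delta$ is well defined, and it is a homomorphism by the Leibniz rule. It also expresses $\dlog f$ in terms of $\dlog a$ and $\dlog b$.

Let $z$ be regular with $f=\theta(z)\in S'$. By (\ref{norm}), $\theta(1-z)$ equals $\sum c_i^pf^i$ up to a factor in $1+pO_w$, and this sum expands to a reduced sum up to another such factor. Hence $\theta(1-z)\in S'$ and $\delta(\theta(1-z))=r(z)\delta(f)$. This proves (A) with $S=\theta^{-1}(S')$. Since $\delta(f)$ is unimodular, and every regular element is part of an independent pair, it also shows that $r$ is well defined.

\medskip

(B): Given a subspace of dimension at most $1$, choose a linear form $\Lambda\colon\Omega^1_\grk\to\grk$ vanishing on it, and a unit $t$ with $\Lambda(\dlog t)\neq0$. Suppose that the $\Lambda\omega(g)$, with $g$ admissible, lie in a finite subgroup $W$. Then
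\[
\{x,y\}\mapsto\Lambda\omega(x)\wedge\Lambda\omega(y)\in\textstyle\bigwedge^2_{\dbF_p}(\grk/W)
\]
is a Steinberg symbol on $K$, because $r(x)$ has residue $0$ or $1$ for regular non-admissible $x$. The elements $\Lambda(\dlog(1-t^n))$, with $n>0$ prime to $p$, are pairwise distinct.  Replacing $t$ by some $1-t^n$, we may thus assume that $\Lambda(\dlog t)\notin W$. For the same reason we can then choose $n$ so that $\Lambda(\dlog t)$ and $\Lambda(\dlog(1-t^n))$ are $\dbF_p$-independent modulo $W$. Since $(t)_L\cup(1-t^n)_L=0$, this contradicts compatibility.
\end{proof}

Proposition \ref{place} now gives a valuation $v=v_w$ on $K$ and a local homomorphism $\pi\colon O_v\to O_w/p$. In particular $K$ has characteristic $0$. Write $\bar\pi$ for the induced map to $\kappa$.

Call $x\in K^\times$ \textbf{finite} at $w$ if it lies in the group generated by those $z\in O_v$ with $\pi(z)\neq0$. The values of the finite elements form a convex subgroup of $v(K^\times)$. For $z$ as above, the lifts of $\pi(z)$ determine a class $\rho(z)\in L^\times/(1+\grm_w)$. Any two factorizations in a valuation ring have a common refinement, so $\rho$ extends to a homomorphism on the finite elements. Put $h_x(w)=w(\rho(x))$ for finite $x$, and otherwise put $h_x(w)=\pm\infty$ according to the sign of $v(x)$. All this depends only on $w$ and $\theta$.

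To compute $\rho$ we use an auxiliary derivation. For the rest of this section let $D\neq0$ be a derivation of $L$ such that
\[
\mu=\inf_{f\in L^\times}w(Df/f)>-\infty,
\]
and assume that $D\varpi=0$ for some $\varpi$ with $0<w(\varpi)<1/16$. The \textbf{depth} of $a\in L^\times$ is $e(a)=w(Da/a)-\mu\geq0$. Let $I=\{y\in L\mid w(y)\geq\mu\}$, and let $\delta(a)$ be the class of $Da/a$ in the $R$-module $I/pI$. By (\ref{norm}) and (\ref{r}), $\delta\circ\theta$ is logarithmic. Let $d$ be the corresponding additive map.

\begin{lem}\label{formula}
Let $z\in K^\times$, $a=\theta(z)$ and $e(a)<1/2$. Put $b=\theta(1-z)$ and $q=(Db/b)/(Da/a)$. Then $h_z(w)>0$ if and only if $w(q)>0$. Moreover, $0<h_z(w)<1/2$ if and only if $0<w(q)<1/2$, and in this case $\rho(z)=-q$.
\end{lem}
\begin{proof}
For $z\in O_v$, additivity of $d$ gives $\pi(z)\delta(a)+(1-\pi(z))\delta(b)=0$. So $w(y+(1-y)q)>1/2$ for any lift $y$ of $\pi(z)$. If $v(z)>0$, this gives $w(q)>0$ and the last assertion. If $v(z)=0$, it gives $w(q)\leq0$. If $v(z)<0$, we apply the first case to $1/z$ and get $w(1-q)>0$.
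\end{proof}

\begin{lem}\label{flat}
For $t\in L\setminus\{0,1\}$ there are $t^\flat,g\in K^\times$, not depending on $w$ or $D$, such that $\theta(g)=1-t$ and the following holds. If
\begin{equation}\label{window}
p\,e(t)<w(t)<1/4,
\end{equation}
then $t^\flat$ and $g$ are finite, $\rho(t^\flat)=t$, $\rho(g)=1$, and $\theta^{-1}(t)$ has a finite representative.
\end{lem}
\begin{proof}
We may assume that (\ref{window}) holds for some $w$ and $D$. Choose $x,y\in K^\times$ with $\theta(x)=t$ and $\theta(y)=1-t$. By compatibility, $y=N(\sum c_i\alpha^i)$ with $\alpha^p=x$ and $c_i\in K$. Put $B_k=\sum_ii^kc_i^px^i$ for $k\geq0$, where $0^0=1$. We show that $t^\flat=-B_1/c_0^p$ and $g=y/c_0^p$ are as required.

Assume (\ref{window}). Let $M$ be a term $c_i^px^i$ of least $v$-value, and put $b_k=\pi(B_k/M)$. Additivity of $d$ gives
\[
d(B_k/M)=b_{k+1}\delta(t)-b_k\delta(\theta M).
\]
The left side is a multiple of $b_k$, so $w(b_{k+1})\geq w(b_k)-e(t)$. By (\ref{norm}), $\pi$ and $d$ take the same values on $y/M$ and $B_0/M$. Hence $b_0\delta(1-t)=b_1\delta(t)$, that is,
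\begin{equation}\label{b1}
w\bigl(b_1-b_0t/(t-1)\bigr)\geq1-e(t)>w(t).
\end{equation}
Thus $w(b_1)\geq w(t)$, and $w(b_k)>0$ for $1\leq k\leq p-1$. By the Vandermonde determinant, $v(c_i^px^i/M)>0$ for all $i\geq1$. Therefore $M=c_0^p$ and $b_0$ has residue $1$. This gives $\rho(g)=1$, and (\ref{b1}) gives $\rho(t^\flat)=t$. Finally, $b_1\neq0$, so $c_i^px^i/c_0^p$ is finite for some $1\leq i\leq p-1$.
\end{proof}

\begin{prop}\label{rho}
The map $\rho$ is surjective, and every class in $V(K)$ has a finite representative. There is an integer $c$ prime to $p$ such that $\rho(x)\equiv\theta(x)^c$ modulo $(L^\times)^p(1+\grm_w)$ for all finite $x$.
\end{prop}
\begin{proof}
The elements of depth less than $1/8p$ generate $L^\times$. If $a$ is one of them, then $a\varpi^k$ satisfies (\ref{window}) for two consecutive integers $k$. So the elements satisfying (\ref{window}) generate $L^\times$, and Lemma \ref{flat} gives the first two assertions.

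Let $x\in O_v$ be regular with $\pi(x)\neq0$. By (\ref{r}), the leading form $\rho(x)$ lies in the field generated over $\grk^p$ by the leading form of $\theta(x)$. Hence $\dlog\rho(x)=c(x)\omega(x)$ with $c(x)\in\grk$. Comparing $g$, $g'$ and $gg'$ for independent admissible $g,g'$, we see that $c(g)$ is a constant $c$. For any $z\in O_v$ with $\pi(z)\neq0$, the vector $\dlog\rho(z)-c\,\omega(z)$ is then parallel to $\omega(zg)$ whenever $g$ is admissible and $zg$ is regular. It therefore vanishes.

Since $\rho$ is surjective, $c\neq0$. Logarithmic forms are closed and are fixed by the Cartier operator. The first property gives $c\in\grk^p$, and the second gives $c^{1/p}=c$. Thus $c\in\dbF_p^\times$.
\end{proof}

In particular, $\bar\pi$ identifies $\bar K_v$ with $\kappa$. Put $\lambda=\zeta-1\in K$.

\begin{prop}\label{AS}
Let $x\in O_v$ and $f=1+\lambda^px$. The residue field of any extension of $w$ to $L'=L(\sqrt[p]{\theta(f)})$ contains a root of $Y^p-Y-\bar\pi(x)$.
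\end{prop}
\begin{proof}
Let $\kappa'$ be generated over $\kappa$ by such a root. We may assume that $\kappa'\neq\kappa$. The substitution $\sqrt[p]f=1+\lambda Y$ shows that $v$ is inert in $K(\sqrt[p]f)$, with residue field $\kappa'$. By compatibility and Proposition \ref{rho}, the residues of those units which are norms from $L'$ form the group $N_{\kappa'/\kappa}(\kappa'^\times)$.

This group contains $y^p-y-\bar\pi(x)$ for all $y\in\kappa$, so its differentials span $\Omega^1_\kappa$. Let $\kappa''$ be the residue field of $L'$. If $\Gal(L'/L)$ were the inertia group, the residues of unit norms would lie in $(\kappa'')^p$, which has degree at most $p$ over $\kappa^p$. Hence $w$ is split or inert in $L'$, the extension $\kappa''/\kappa$ is Galois, and every norm from $\kappa''$ is a norm from $\kappa'$.

Suppose that $\kappa'\not\subseteq\kappa''$. Write $\kappa$ as a function field in one variable over a Hilbertian field $k$, and choose $z$ transcendental over $k$ with $\kappa''=\kappa(z)$. For infinitely many $c\in k$, the place $z=c$ of $k(z)$ has a unique extension to $\kappa'\kappa''$. For almost all of these, the induced place of $\kappa$ is split in $\kappa''$ and inert in $\kappa'$. At such a place some norm from $\kappa''$ has order $1$, while all norms from $\kappa'$ have order divisible by $p$. This is a contradiction.
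\end{proof}

\section{Harmonic functions}\label{harmonic}
Fix a real valuation on $\bar l$ which takes the value $1$ at $p$. For a pencil $F$, let $Y_F$ be its smooth projective curve over $l$.

\begin{defin}
A real valuation $\eta$ on $F$, extending that of $l$, is \textbf{good} if its residue extension is transcendental, its value group meets $(0,1/16)$, and the curve with function field $L/F$ has a semistable model over the valuation ring of the henselization $F^h$.
\end{defin}

\begin{lem}\label{good}
Every nonempty open subset of $Y_F(\bar l)$, in the valuation topology, contains a closed disc whose Gauss point induces a good valuation.
\end{lem}
\begin{proof}
After a finite Galois extension $F_1/F$, which provides enough marked points and a level structure prime to $p$, the curve has semistable reduction at all valuations of residue characteristic $p$ \cite[2.24]{dJ}. Choose a small disc on which some $\tau\in F$ is a coordinate and over which the cover $F_1/F$ splits. These data are defined over a finite extension $l'$ of $l^h$, and we may assume that its value group meets $(0,1/16)$. Take a point $Q$ of the disc with $l^h(\tau(Q))=l'$. By Krasner's lemma, at the Gauss point of a small enough disc around $Q$, the field $F^h$ contains $l'$. It therefore contains $F_1$.
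\end{proof}

Let $\eta$ be good, and let $C$ be the completed algebraic closure of $(F,\eta)$, containing $\bar l$ as a valued subfield. We call the Berkovich curve $\calX$ over $C$ attached to $L/F$ a \textbf{good fiber} of $F$. We refer to \cite{BPR} for the structure of such curves.

Let $\dbH\subset\calX$ be the metric space of points of types $2$, $3$ and $4$, and let $w_\xi$ be the valuation at $\xi\in\dbH$. For a nonzero rational function $f$, the function $\xi\mapsto w_\xi(f)$ is piecewise affine with integer slopes. At a point of type $2$ the outgoing slopes are the orders of the reduction of $f$ on the residue curve, so their sum is $0$.

Fix a nonzero $F$-derivation $D$ of $L$, and define $\mu(\xi)$ and $e_\xi$ as in \S\ref{wild} for all $\xi\in\dbH$.

\begin{lem}\label{mu}
The function $\mu$ is finite, and is continuous on each segment in $\dbH$.
\end{lem}
\begin{proof}
It suffices to treat a short segment starting at a given point $\xi_0$. We may multiply $D$ by a rational function. Henselization and unramified extension of $(L,w_\xi)$ do not change $\mu(\xi)$, which measures the operator norm of $D$. The semistable model is, \'etale locally, \'etale over an affine line or over a curve $xy=c$. We are thus reduced to $L=k(T)$ and $D=d/dT$, for a subfield $k$ of $C$ with dense algebraic closure. Then $\mu(\xi)=\inf w_\xi(f'/f)$ over all nonzero $f\in k[T]$. This is finite, and it is upper semicontinuous in $\xi$.

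We use key polynomials, as in \cite{MacLane}. Let $B\subset C$ be an open or closed disc, and let $\varphi\in k[T]$ be monic of least degree with a root $\alpha\in B$. Nonzero polynomials of lower degree have constant value on $B$. Let $\mu_B$ be the infimum of the values of $f'/f$ for these polynomials. Let $\xi$ be the point of a closed disc which lies in $B$ and contains $\alpha$. For $f=\sum f_j\varphi^j$ with $\deg f_j<\deg\varphi$, evaluation at $\alpha$ and induction give $w_\xi(f_j\varphi^j)\geq w_\xi(f)$. Hence
\begin{equation}\label{muformula}
\mu(\xi)=\min\{\mu_B,\ w_\xi(\varphi')-w_\xi(\varphi)\}.
\end{equation}

Taking for $B$ the closed disc of $\xi$, we see that $\mu(\xi')\leq\mu(\xi)$ for all $\xi'$ below $\xi$. With upper semicontinuity, this gives continuity at $\xi_0$ from above. For continuity from below, take for $B$ the maximal open disc below $\xi_0$ which the segment enters. As $\xi\to\xi_0$, the right side of (\ref{muformula}) has a limit which is at least $\mu(\xi_0)$.
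\end{proof}

The results of \S\ref{wild} now apply to $w_\xi$ for every point $\xi$ of type $2$. We write $\rho_\xi$, $\bar\pi_\xi$ and $h_x(\xi)$ accordingly.

\begin{lem}\label{local}
Let $x\in K^\times$, and let $\xi_0$ be a point of a segment in $\dbH$. Let $\xi$ range over the type $2$ points of the segment near $\xi_0$, including $\xi_0$ if it has type $2$. Then either there is $x'\in L^\times$ with $\rho_\xi(x)=x'$ for all these $\xi$, or $h_x(\xi)\to+\infty$, or $h_x(\xi)\to-\infty$, as $\xi\to\xi_0$.
\end{lem}
\begin{proof}
Choose $t$ satisfying (\ref{window}) at $\xi_0$. By Lemma \ref{mu} it does so nearby. Take $t^\flat,g$ from Lemma \ref{flat}. The depth of $\theta(g)=1-t$ is $w_\xi(t)+e_\xi(t)<1/2$. So for each $N\in\dbZ$ we can choose $z_N\in\{x(t^\flat)^N,x(t^\flat)^Ng\}$ such that $\theta(z_N)$ has depth less than $1/2$ at $\xi_0$, and hence nearby. Let $q_N\in L$ be attached to $z_N$ by Lemma \ref{formula}. Note that $h_{z_N}(\xi)=h_x(\xi)+Nw_\xi(t)$.

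Suppose that $h_x(\xi_i)$ has a finite limit $h$ for some sequence $\xi_i\to\xi_0$. Choose $N$ with $0<h+Nw_{\xi_0}(t)<1/2$. By Lemma \ref{formula} and continuity, $0<w_\xi(q_N)<1/2$ near $\xi_0$. The same lemma then gives $\rho_\xi(x)=-q_Nt^{-N}$.

Otherwise $|h_x(\xi)|\to\infty$. Near $\xi_0$ we then have $w_\xi(q_0)\geq1/2$ where $h_x>0$, and $w_\xi(q_0)\leq0$ where $h_x<0$. So the sign of $h_x$ is constant.
\end{proof}

Thus $h_x$ extends to a function $\dbH\to[-\infty,\infty]$ which is continuous on segments. Where it is finite it has the following properties.
\begin{enumerate}
\item[(H1)] At a point $\xi$ of type $2$, its slopes are those of any representative of $\rho_\xi(x)$. In particular they are integers with sum $0$.
\item[(H2)] On a segment it is affine near a point of type $3$, and constant near a point of type $4$. Its slope vanishes at a type $3$ point where $h_x=0$.
\item[(H3)] A compact segment has only finitely many points with a nonzero slope in a direction leaving the segment.
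\end{enumerate}

Let $W_x$ be the set of type $2$ points $\xi$ such that $h_x(\xi)=0$ and $\bar\pi_\xi(x)$ is nonconstant on the residue curve.

\begin{lem}\label{genus}
The set $W_x$ is finite. If it is nonempty, then for some $N$ the order of $\theta(1+\lambda^px^N)$ at some point of $\calX(C)$ is prime to $p$.
\end{lem}
\begin{proof}
For $N\geq2$ prime to $p$, let $\calX_N$ be the curve obtained from $\calX$ by extracting a $p$th root of $\theta(1+\lambda^px^N)$. By Proposition \ref{AS}, above each point of $W_x$ there is a point of $\calX_N$ whose residue curve dominates $Y^p-Y=T^N$. This last curve has genus $(p-1)(N-1)/2$. The sum of the genera of all residue curves of $\calX_N$ is at most the genus of $\calX_N$. So $W_x$ is finite. If it is nonempty, then the genus of $\calX_N$ is unbounded, and some $\calX_N\to\calX$ is ramified.
\end{proof}

\begin{prop}\label{masses}
Either $h_x$ is constant, possibly infinite, or else $h_x$ is finite everywhere and $W_x\neq\emptyset$. If $h_x$ is finite, there are integers $\sigma_P(x)$, $P\in\calX(C)$, almost all zero and with sum $0$, such that
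\[
h_x(\xi)-\sigma_P(x)w_\xi(t_P)
\]
is constant near $P$, where $t_P$ is a local parameter. The slope of $h_x$ into an open disc is the sum of the $\sigma_P(x)$ over that disc.
\end{prop}
\begin{proof}
Assume that $h_x$ is nonconstant. Then it is finite with nonzero slope somewhere. Consider paths along which $h_x$ is finite with positive slope, necessarily at least $1$. If $h_x$ is bounded on such a path, the path has finite length and converges to a point of $\dbH$. By (H1) and (H2), this point has type $2$ or $3$ and the path can be continued. The same holds in the descending direction. So every point with a nonzero slope is joined by a monotone path to a point where $h_x=0$, and that point lies in $W_x$.

For $\gamma>0$, the ascending paths from the finite set $W_x$ up to height $\gamma$ form a finite graph. Otherwise K\"onig's lemma would give one such path with infinitely many branch points, contrary to (H3). This graph contains all segments with nonzero slope on which $0\leq h_x\leq\gamma$. By (H1), the sum of the slopes crossing a given height is independent of that height. The same holds for negative heights, with the same sum.

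Hence all slopes are bounded, so $h_x$ is finite everywhere. Also $h_x$ is bounded on a skeleton of $\calX$ containing $W_x$. A path which leaves the skeleton runs down into a disc, where it can branch only finitely often. So the paths end in finitely many rays of constant slope, which tend to points of $\calX(C)$. These slopes are the $\sigma_P(x)$.
\end{proof}

Let $F'\neq F$ be another pencil. The map $\calX\to (Y_{F'})_C$ is finite and surjective. So any good fiber of $F$ and any good fiber of $F'$ have type $2$ points inducing the same valuation on $L$. By Proposition \ref{masses}, the set
\[
O=\{x\in K^\times\mid h_x>-\infty\}\cup\{0\}
\]
is therefore the same for all good fibers of all pencils. It is a valuation ring, being a coarsening of each $O_{v_w}$, and its units are the finite elements. By Proposition \ref{rho},
\begin{equation}\label{divisible}
K^\times=O^\times(K^\times)^p.
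\end{equation}
Let $K_0$ be the residue field of $O$. Since $x\mapsto h_x(\xi)$ satisfies the ultrametric inequality, each $\sigma_P$ is a valuation $K_0^\times\to\dbZ$, possibly trivial. We regard it also as a map $O\to\dbZ\cup\{\infty\}$. The points $P$ which are algebraic over $F$ lie above horizontal divisors of $L$.

\begin{prop}\label{sigma}
\begin{enumerate}
\item[(a)] For $x\in O^\times$, one has $p\mid\sigma_P(x)$ if and only if $p\mid\ord_P\theta(x)$.
\item[(b)] If $P$ lies above a divisor $H$ of $L$, then $\sigma_P$ is nontrivial, and its equivalence class depends only on $H$.
\item[(c)] If $P$ lies above $H$, $x\in O^\times$ and $\sigma_P(1-x)>0$, then $\theta(x)$ has a representative with residue $1$ along $H$.
\item[(d)] One has $\dbQ(\zeta)\subseteq O$, and all $\sigma_P$ are trivial on $\dbQ(\zeta)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a): Apply Proposition \ref{rho} at a type $2$ point far out on the ray to $P$, and compare slopes in the direction of $P$.

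\medskip

(b): By (a) and (\ref{divisible}), $\sigma_P$ is nonzero modulo $p$, and its kernel modulo $p$ depends only on $H$. Inequivalent discrete valuations are independent, so the assertion follows.

\medskip

(c): Put $y=1-x$. If $\sigma_P(y)$ is an integer prime to $p$, use (a) and the vanishing of the tame symbol of $\theta(y),\theta(x)$ at $H$. Otherwise choose $y_0$ of least positive value. This value is prime to $p$, and the previous case applies to both $1-y_0$ and $x(1-y_0)$.

\medskip

(d): For a nonzero algebraic integer $c\in K$ we have $h_c\geq0$, so $h_c$ is constant by Proposition \ref{masses}. It can be infinite only if $h_p$, and hence $h_\lambda$, is infinite. Suppose that this is so. As $\rho$ is surjective, there is $x\in O^\times$ with $W_x\neq\emptyset$. Then every $\sigma_P$ vanishes on every $1+\lambda^px^N$. By (a), this contradicts Lemma \ref{genus}.
\end{proof}

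\section{Pencils}\label{pencils}
The integers $\sigma_P(x)$ could a priori depend on the pencil, on the good fiber, and on the point $P$ above a divisor. We now show that they are the orders of a single element of $\bar L^\times\otimes\dbQ$. Call $a\in\bar L^\times$ \textbf{ramified} at a divisor if its order there is prime to $p$.

\begin{lem}\label{family}
Let $\calH$ be an infinite set of irreducible curves of bounded degree on $X_{\bar l}$, and let $\calA\subseteq\bar L^\times$. Assume that along each $H\in\calH$ some $a\in\calA$ is ramified. Assume also that for each $a\in\calA$ and almost all $H\in\calH$, the divisor of $a$ on the normalization of $H$ is divisible by $p$. Then there is a pencil of $\bar L$ such that the elements of $\calA$ are ramified only at vertical divisors.
\end{lem}
\begin{proof}
Take a positive-dimensional component of the Zariski closure of $\calH$ in the Hilbert scheme. Over a smooth dense open subset $B$ of it, the normalizations of the curves form a smooth projective family $\beta\colon\calC\to B$ with irreducible fibers. The map $\varphi\colon\calC\to X_{\bar l}$ is dominant, so it is smooth and surjective over a dense open set $U$. For $a\in\calA$, the part of the divisor of $\varphi^*a$ which dominates $B$ is divisible by $p$, since this holds on a dense set of fibers.

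Let $H\in\calH$ meet $U$, and let $a\in\calA$ be ramified along $H$. Since $\varphi^{-1}(H\cap U)$ is reduced, none of its components dominates $B$. Their closures are therefore unions of fibers of $\beta$. In other words, $H$ is the only member of the family through any point of $H\cap U$.

Thus $\beta$ is constant on the fibers of $\varphi$ over a Zariski dense set. By constructibility it is constant on the general fiber, so it factors through a rational map $X_{\bar l}\dashrightarrow B$. Hence $B$ is a curve and $\varphi$ is birational. The required pencil is $\bar l(B)$.
\end{proof}

Let $\calS$ be the set of all $z\in O^\times$ such that $\theta(z)$ is ramified along some geometrically irreducible ample curve on $X$. By (\ref{divisible}) and Bertini's theorem, $\calS$ generates $O^\times$.

\begin{prop}\label{Ez}
For $z\in\calS$ there is a pencil $E_z$ of genus $0$ such that $\theta(z)$ is ramified only at vertical divisors, and $h_z$ is constant on each good fiber of $E_z$.
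\end{prop}
\begin{proof}
Choose a good fiber $\calX$ of some pencil, with a point $P$ such that $p\nmid\sigma_P(z)$. Replacing $z$ by $1/z$ if necessary, we assume that $\sigma=\sigma_P(z)>0$. For large $m$, the ray to $P$ has a type $2$ point at which $h_z=mh_p$. There $z/p^m$ reduces to $T^\sigma$, for a coordinate $T$ on the residue line. So $h_{z-p^m}$ has slope $1$ into the residue disc at $T=1$. This disc contains no pole of $z$. By Proposition \ref{masses} it contains a point $P_m$ at which $\sigma_{P_m}(z-p^m)$ is positive and prime to $p$.

By Proposition \ref{sigma}(a), $P_m$ lies above a divisor $H_m$ at which $\theta(z-p^m)$ is ramified. The $P_m$ are distinct, and only finitely many horizontal divisors are exceptional over $X$. So infinitely many distinct $H_m$ are curves on $X$. Let $\calH$ be the set of their geometric components.

On a good fiber of any pencil, $z-p^m$ has the same poles as $z$, and it has as many zeros as poles. By Proposition \ref{sigma}(a), the number of points at which $\theta(z-p^m)$ is ramified is thus bounded independently of $m$. So the curves in $\calH$ have bounded degree over each pencil. Using two different pencils, we conclude that they have bounded degree on $X$.

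Let $\calA$ consist of representatives of the classes $\theta(f)$, $f\in\dbQ(\zeta)(z)^\times$. For such $f$ and almost all $m$, the quotient $f(z)/f(p^m)$ is a $1$-unit for $\sigma_{P_m}$. By Proposition \ref{sigma}(a) and (d), $\theta(f(p^m))$ is ramified at no divisor, so it comes from $H^1(X,\mu_p)$. By Proposition \ref{sigma}(c), the divisor of $\theta(f)$ on the normalization of $H_m$ is therefore divisible by $p$.

Lemma \ref{family} now gives a pencil of $\bar L$. It has infinitely many vertical curves in common with each of its Galois conjugates, namely those in $\calH$. So it is Galois invariant, and descends to a pencil $E_z$ of $L$. Since an ample curve is vertical, the rational map $X\dashrightarrow Y_{E_z}$ is not a morphism, and $E_z$ has genus $0$. Finally, the classes $\theta(1+\lambda^pz^N)$ are unramified on every good fiber of $E_z$. By Lemma \ref{genus} and Proposition \ref{masses}, $h_z$ is constant there.
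\end{proof}

\begin{prop}\label{lift}
There is a homomorphism $\Theta\colon K_0^\times\to(\bar L^\times/\bar l^\times)\otimes\dbQ$ such that $\sigma_P(x)=\ord_H\Theta(x)$ whenever $P$ is a point of a good fiber lying above the divisor $H$ of $\bar L$.
\end{prop}
\begin{proof}
Every divisor is horizontal for some pencil. So $\Theta(x)$ is unique if it exists, and it suffices to construct $\Theta(z)$ for $z\in\calS$. Put $Y=Y_{E_z}$.

\medskip

\textbf{Step 1:} \textsl{The orders of $z$ come from $Y$.}
Let $Q\in Y(\bar l)$, with local parameter $t$. By Lemma \ref{good} there is a sequence of discs tending to $Q$ whose Gauss points $\eta_i$ are good. Let $h_i$ be the constant value of $h_z$ on the fiber over $\eta_i$.

Let $\calX$ be a good fiber of a pencil other than $E_z$, and let $P\in\calX(C)$ lie above $Q$ with ramification index $e_P$. As $\calX\to Y_C$ is finite and open, there are type $2$ points $\xi_i\to P$ above the $\eta_i$. Since $h_z(\xi_i)$ depends only on the valuation induced on $L$, it equals $h_i$. Proposition \ref{masses} gives
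\[
\sigma_P(z)=e_Pm_Q,\qquad\text{where }\ m_Q=\lim_i h_i/\eta_i(t).
\]
The numbers $m_Q$ do not depend on $\calX$ or $P$. They are rational, and almost all are $0$. If instead $P$ lies above an $E_z$-horizontal divisor, then $\sigma_P(z)=0$ by Propositions \ref{Ez} and \ref{sigma}(b).

Let $\Delta(z)$ be the pullback of $\sum m_QQ$ to any smooth model of $\bar L$ which maps to $Y$. We have shown that $\sigma_P(z)$ is the coefficient of $H$ in $\Delta(z)$, for every $H$ and every $P$ above it. In particular $\Delta(zz')=\Delta(z)+\Delta(z')$ when $z,z',zz'\in\calS$.

\medskip

\textbf{Step 2:} \textsl{The degree $a_z=\sum m_Q$ is zero.}
Choose a geometrically irreducible ample curve which is $E_z$-horizontal, and $z'\in O^\times$ with $\theta(z')$ ramified along it. Then $z'$ and $z''=zz'$ lie in $\calS$, and their pencils differ from $E_z$. Let $\Phi,\Phi',\Phi''$ be the numerical classes of the fibers of the three pencils on a common model. They have square $0$, whereas $\Phi\cdot\Phi'$ and $\Phi\cdot\Phi''$ are positive. Moreover,
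\[
a_z\Phi+a_{z'}\Phi'=a_{z''}\Phi''.
\]
Suppose that $a_z\neq0$. Squaring gives $a_{z'}=0$, and intersecting with $\Phi$ then gives $a_{z''}=0$, which is absurd.

Since $Y$ has genus $0$, the divisor $\Delta(z)$ is a rational multiple of a principal divisor.
\end{proof}

\section{Valuations and embeddings}\label{valuations}
We can now prove our main result.

\begin{thm}\label{main}
Let $L$ be finitely generated of transcendence degree at least $2$ over a field of characteristic $0$, and let $K$ be any field. Assume that both contain a root of unity of order $p$. Let $\theta\colon V(K)\to V(L)$ be a compatible isomorphism, for instance one induced by an isomorphism $(G_L)_{[3]}\cong(G_K)_{[3]}$. Then there are a valuation $v$ on $K$ satisfying {\rm(i)} and {\rm(ii)}, a field embedding $\pi\colon\bar K_v\to L$, and $n\in\dbF_p^\times$ such that
\[
\theta(x)=\pi(\bar x)^n\quad\text{in }V(L),\qquad\text{for all }x\in O_v^\times .
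\]
The triple $(O_v,\pi,n)$ is unique.
\end{thm}
\begin{proof}
Let $v$ be the valuation with ring $O$ and residue field $K_0$. It satisfies (i) by (\ref{divisible}). For a divisor $H$ of $\bar L$, let $\sigma_H=\ord_H\circ\,\Theta$. By Proposition \ref{lift}, this is a valuation on $K_0$.

\medskip

\textbf{Step 1:} \textsl{The embedding.}
For $x\in K_0\setminus\{0,1\}$, the elements $\Theta(x)$ and $\Theta(1-x)$ are algebraically dependent over $\bar l$. Otherwise both would vanish at some divisor $H$, which is impossible for the valuation $\sigma_H$. Put
\[
\omega(x)=\dlog\Theta(x)\in\Omega^1_{\bar L/\bar l}.
\]
For regular $x$ we get $\omega(1-x)=r(x)\omega(x)$, where $r(x)\in\bar L$ is algebraic over $\bar l(\Theta(x))$. Comparing residues at a zero and at a pole of $\Theta(x)$ shows that $r(x)$ is nonconstant. So all regular elements are admissible. Elements of $\calS$ with different pencils are independent. Thus (A) and (B) hold for $K_0$, with $R=\bar L$.

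The regular elements generate $K_0^\times$, so Proposition \ref{place} gives an embedding $\pi\colon K_0\to\bar L$. For regular $x$, the form $\dlog\pi(x)$ is a nonzero multiple of $\omega(x)$. Comparing independent elements and their product, we get $\dlog\pi=c\,\omega$ for a single $c\in\bar L^\times$. Since these forms are closed, $c$ is constant. Taking residues,
\begin{equation}\label{orders}
\ord_H\pi(x)=c\,\sigma_H(x)\qquad\text{for all }H.
\end{equation}
As $\sigma_H$ is nonzero modulo $p$, the number $c$ is rational with denominator prime to $p$. If $\pi(x)$ is nonconstant, then $\pi(x)-j$ has a simple zero for almost all $j\in\dbZ$. So the numerator of $c$ is also prime to $p$.

By (\ref{orders}) and Proposition \ref{sigma}(b), the set of zeros of $\pi(x)-j$ is stable under $\Gal(\bar l/l)$ for all $j\in\dbZ$. A nonconstant $\pi(x)$ therefore agrees with each of its conjugates on infinitely many curves, so it lies in $L$. Hence $\pi(K_0)\subseteq L$.

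\medskip

\textbf{Step 2:} \textsl{Comparison with $\theta$.}
Regard $\pi$ as a map on $O$. By (\ref{orders}) and Proposition \ref{sigma}(a), for each divisor $H$ of $L$ there is $n_H\in\dbF_p^\times$ with $\ord_H\theta(x)\equiv n_H\ord_H\pi(x)$ modulo $p$ for all $x\in O^\times$.

Let $H,H'$ cross transversally at a point of a smooth model, with local equations $f,f'$. Choose $x\in O^\times$ with $\theta(x)=f/f'$. Then $\theta(x)$, and hence $\pi(x)$, is unramified at the exceptional divisor over that point. This gives $n_H=n_{H'}$. Any two divisors are crossed transversally by a general hyperplane section of a suitable model. So $n_H$ is a constant $n$.

Thus $\varepsilon(x)=\theta(x)\pi(x)^{-n}$ lies in $H^1(X,\mu_p)$. Let $H$ be a smooth geometrically irreducible hyperplane section of $X$. By the Lefschetz theorem, $H^1(X,\mu_p)$ injects into $V(l(H))$. By Proposition \ref{sigma}(c) and (\ref{orders}), $\varepsilon$ is therefore trivial on the $1$-units of $\sigma_H$. By weak approximation, the $1$-units for two such sections generate $O^\times$. Hence $\varepsilon=1$. Since $\theta$ is injective, (ii) follows.

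\medskip

\textbf{Step 3:} \textsl{Uniqueness.}
Let $(O_v,\pi,n)$ be any triple as in the theorem, and let $H$ be a divisor of $L$. Let $v_H$ be the composite of $v$ with $\ord_H\circ\,\pi$, and let $\chi$ be $\ord_H\circ\,\theta$ modulo $p$. Then $\chi$ vanishes on the $v_H$-units, but not on an element $t$ of least positive value. If $\chi(x)\neq0$, then $v_H(x)>0$ exactly when $\chi(1-x)=0$. If $\chi(x)=0$ and $v_H(x)>0$, then $x=(x+t)-t$ is a difference of two such elements.

So $\theta$ determines $v_H$, and with it the finest proper coarsening $v$. It then determines the zeros of $\pi(\bar x)-j$ for all $x\in O_v$ and $j\in\dbZ$. As in Step 1, these determine $\pi$, and hence $n$.
\end{proof}

Call two isomorphisms $(G_L)_{[3]}\to(G_K)_{[3]}$ \textbf{equivalent} if the maps which they induce on $G^{[2]}$ differ by a scalar.

\begin{cor}\label{isom}
Let $K,L$ be as in Theorem \ref{main}, and assume that $K$ is also finitely generated of transcendence degree at least $2$ over some field. Then the field isomorphisms $K\to L$ correspond bijectively to the equivalence classes of isomorphisms $(G_L)_{[3]}\to(G_K)_{[3]}$. For $p=2$, the fields $K$ and $L$ are isomorphic if and only if their Witt rings are.
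\end{cor}
\begin{proof}
Let $\theta$ be compatible. A nontrivial valuation on $K$ is independent of some divisorial valuation, so by approximation it cannot satisfy (ii). The same holds for $L$. Theorem \ref{main}, applied to $\theta$ and $\theta^{-1}$, therefore gives embeddings $K\to L$ and $L\to K$. Their composites induce scalars on $V(K)$ and $V(L)$. By uniqueness they are the identity maps. Uniqueness also gives the injectivity of the correspondence.
\end{proof}

\begin{cor}\label{characterization}
Let $K,L$ be as in Theorem \ref{main}, and assume that $L$ has finite transcendence degree over $\dbQ$. The following are equivalent:
\begin{enumerate}
\item[(a)] $(G_K)_{[3]}\cong(G_L)_{[3]}$;
\item[(b)] the maximal pro-$p$ Galois groups of $K$ and $L$ are isomorphic;
\item[(c)] there is a compatible isomorphism $V(K)\to V(L)$;
\item[(d)] $K$ has a valuation which satisfies {\rm(i)} and {\rm(ii)} and whose residue field is isomorphic to $L$.
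\end{enumerate}
For $p=2$ they are also equivalent to the isomorphism of the Witt rings.
\end{cor}
\begin{proof}
For (d)$\Rightarrow$(b) see \cite[Example 22.1.6]{EfratBook}, and (b)$\Rightarrow$(a)$\Rightarrow$(c) is clear. For (c)$\Rightarrow$(d), put $K'=\pi(\bar K_v)$. Then $L^\times=K'^\times(L^\times)^p$, and we must show that $K'=L$.

Suppose first that $L/K'$ is transcendental, and take a derivation $\partial\neq0$ of $L$ which vanishes on $K'$. Since $l$ has finite transcendence degree, $\partial$ preserves the coordinate ring $A$ of some smooth affine model of $L/l$. Choose a nonconstant $f\in A$ with $\partial f\neq0$. For almost all $j\in\dbZ$ there is a curve $H$ on this model along which $f-j$ is a uniformizer and $\partial f$ is a unit. Some $y\in K'^\times$ has $\ord_Hy\neq0$. Then $\partial y/y$ has a pole along $H$, although it is $0$. So $L/K'$ is algebraic.

Next let $\tau$ be a $K'$-embedding of $L$ into a finite extension $M$ of $\bar L$, and let $f\in L$ be nonconstant. For all $j\in\dbZ$, the quotient $(f-j)/(\tau f-j)$ is a $p$th power in $M$. If $\tau f\neq f$, it has a simple zero for almost all $j$. Hence $\tau$ is the identity.

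Let $K''$ be generated over $K'$ by a transcendence basis of $l/\dbQ$. A $K''$-embedding of $L$ into its algebraic closure maps $l$ into $\bar l$, so its image lies in a finite extension of $\bar L$. By the previous paragraph, $L=K''$. Thus $L/K'$ is finite. The same paragraph now applies to all $K'$-embeddings, and gives $L=K'$.
\end{proof}

\begin{rem}
Transcendence degree $1$ cannot be allowed in these results. The function fields of all curves over $\bar\dbQ$ have free maximal pro-$p$ Galois groups of countably infinite rank. Our method needs valuations of residue characteristic $p$, so it says nothing about fields of positive characteristic. Finally, when $L$ has infinite transcendence degree over $\dbQ$ and $K$ is arbitrary, we do not claim that the embedding in Theorem \ref{main} is surjective.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, in: Tropical and Non-Archimedean Geometry, Contemp. Math. 605, Amer. Math. Soc., 2013, 93--121.

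\bibitem{BK86} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986), 107--152.

\bibitem{Bogomolov91} F. Bogomolov, \emph{On two conjectures in birational algebraic geometry}, in: Algebraic Geometry and Analytic Geometry (Tokyo, 1990), Springer, 1991, 26--52.

\bibitem{BT08} F. Bogomolov and Yu. Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. 18 (2008), 400--462.

\bibitem{CP21} A. Cadoret and A. Pirutka, \emph{Reconstructing function fields from Milnor K-theory}, arXiv:1808.04944.

\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{Efrat95} I. Efrat, \emph{A Galois-theoretic characterization of $p$-adically closed fields}, Israel J. Math. 91 (1995), 273--284.

\bibitem{EfratBook} I. Efrat, \emph{Valuations, Orderings, and Milnor $K$-Theory}, Math. Surveys Monogr. 124, Amer. Math. Soc., 2006.

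\bibitem{EM12} I. Efrat and J. Min\'a\v c, \emph{Small Galois groups that encode valuations}, Acta Arith. 156 (2012), 7--17.

\bibitem{EM17} I. Efrat and J. Min\'a\v c, \emph{Galois groups and cohomological functors}, Trans. Amer. Math. Soc. 369 (2017), 2697--2720.

\bibitem{GS} P. Gille and T. Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, Cambridge Univ. Press, 2006.

\bibitem{GM17} P. G{\l}adki and M. Marshall, \emph{Witt equivalence of function fields over global fields}, Trans. Amer. Math. Soc. 369 (2017), 7861--7881.

\bibitem{Koenigsmann95} J. Koenigsmann, \emph{From $p$-rigid elements to valuations (with a Galois-characterization of $p$-adic fields)}, J. Reine Angew. Math. 465 (1995), 165--182.

\bibitem{KS} J. Koenigsmann and K. Strommen, \emph{Recovering $p$-adic valuations from pro-$p$ Galois groups}, arXiv:1506.05956.

\bibitem{MacLane} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. 40 (1936), 363--395.

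\bibitem{MinacSpira90} J. Min\'a\v c and M. Spira, \emph{Formally real fields, Pythagorean fields, $C$-fields and $W$-groups}, Math. Z. 205 (1990), 519--530.

\bibitem{OpenAI1} OpenAI, \emph{Reconstruction of function fields from mod-$\ell$ Milnor K-theory}, preprint, October 2026, github.com/openai/math.

\bibitem{OpenAI2} OpenAI, \emph{Reconstruction from Milnor K-theory modulo the characteristic}, preprint, October 2026, github.com/openai/math.

\bibitem{PSCL94} R. Perlis, K. Szymiczek, P. E. Conner and R. Litherland, \emph{Matching Witts with global fields}, Contemp. Math. 155, Amer. Math. Soc., 1994, 365--387.

\bibitem{Pop12} F. Pop, \emph{On the birational anabelian program initiated by Bogomolov I}, Invent. Math. 187 (2012), 511--533.

\bibitem{Pstragowski} P. Pstragowski, \emph{The Elementary Type Conjecture is true}, arXiv:2612.34634.

\bibitem{Topaz16} A. Topaz, \emph{Reconstructing function fields from rational quotients of mod-$\ell$ Galois groups}, Math. Ann. 366 (2016), 337--385.

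\bibitem{Topaz17} A. Topaz, \emph{Commuting-liftable subgroups of Galois groups II}, J. Reine Angew. Math. 730 (2017), 65--133.

\bibitem{Topaz22} A. Topaz, \emph{Algebraic dependence and Milnor K-theory}, arXiv:2211.14665.

\end{thebibliography}

\end{document}
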